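\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notations}[thm]{Notations}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\title{The WKB method and finite time blow-up for the sine-Gordon equation in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\mathcal N$ be the class of smooth functions $F:\R\to\R$ which vanish at $0$ and are bounded together with all their derivatives. For $F\in\mathcal N$ we study the scalar wave equation
\begin{equation}\label{nlw}
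\left\{
\begin{array}{l}
\partial_t^2u-\Delta u+F(u)=0,\qquad u(t,x)\in\R,\quad x\in\R^d,\\[2pt]
(u,\partial_tu)(0)=(u_0,u_1)\in \mathcal H^s:=H^s(\R^d)\times H^{s-1}(\R^d).
\end{array}
\right.
\end{equation}
The model is the sine-Gordon equation, $F(u)=\sin u$.

For $s>d/2$, the energy inequality and Moser's estimates give the following standard facts. There is a unique maximal solution in $\mathcal C([0,T^*[,\mathcal H^s)$, and it is smooth if the data are in $\mathcal C_0^\infty$. If $T^*<\infty$, then $u$ is unbounded on $[0,T^*[\times\R^d$. If $T<T^*$, the solution on $[0,T]$ persists, and varies continuously, under small changes of the data in $\mathcal H^s$ and of $F$ in $\mathcal C_b^\infty$.

\begin{defi}
The solution of \eqref{nlw} \emph{blows up by time $T$} if $T^*\le T$.
\end{defi}

The $\mathcal H^1$ and $\mathcal H^2$ norms cannot blow up, because $F$ is Lipschitz. It is an old question whether the solution can nevertheless become unbounded. We show that it can.

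\begin{thm}\label{thmSG}
Let $F(u)=\sin u$, $d\ge 23$, $m=\lfloor (d-1)/2\rfloor$ and
\begin{equation}\label{range}
\frac d2<s<\frac{20m-57}{14}.
\end{equation}
For every $T>0$ there are compactly supported data in $\mathcal H^s$ whose solution blows up by time $T$.
\end{thm}

The interval \eqref{range} is not empty for $d=23$ and for all $d\ge25$, and its right endpoint is about $5d/7$. So for any $k$, in large enough dimension, a solution of class $\mathcal C^k$ of the sine-Gordon equation becomes unbounded in finite time.

If an arbitrarily small change of the nonlinearity is allowed, the data can be taken in $\mathcal C_0^\infty$.

\begin{thm}\label{thmF}
Let $d\ge19$, $m=\lfloor (d-1)/2\rfloor$ and $0\le\nu<\frac m2-\frac{49}{12}$. Let $F_0\in\mathcal N$ and $\eps,T>0$. There are $F\in\mathcal N$ with
$$|(F-F_0)^{(k)}(v)|\le C_k\,\eps\,(1+|v|)^{-\nu}\qquad(k\ge0,\ v\in\R),$$
where $C_k$ depends only on $k$, and data in $\mathcal C_0^\infty(\R^d)$ whose solution blows up by time $T$.
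\end{thm}

Let us place these statements among earlier results. For $d\le9$, smooth solutions of \eqref{nlw} are global, by the work of Heinz, Pecher, Brenner and von Wahl (see \cite{BvW} and the references in \cite{Tao}). The closest result to ours is due to T.~Tao \cite{Tao}. For $d\ge11$ he constructs a \emph{system} of two equations, with a nonlinearity designed for the purpose and having bounded derivatives, for which a smooth solution blows up. The sine-Gordon equation is the model example of that paper, but neither it nor any scalar equation is covered. As far as we know, Theorem \ref{thmSG} is the first blow-up result for classical real solutions of the sine-Gordon equation, and Theorem \ref{thmF} gives the first scalar counterexample to global regularity in the class $\mathcal N$.

Blow-up is also known for defocusing \emph{energy-supercritical} powers: see \cite{SWZ1,BC} for complex solutions, and the recent works \cite{CIP,SWZ2} for real ones. These constructions rest on self-similar profiles, and hence on the growth of the nonlinearity. They do not apply to a bounded $F$.

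Our argument resembles the method by which L.~Thomann \cite{Th}, after Burq, G\'erard and Tzvetkov \cite{BGT}, proves instability for Schr\"odinger equations. At frequency $1/h$ one localizes at the parabolic scale $\sqrt h$. At that scale the nonlinear problem is replaced by linear equations with known sources. One then compares two solutions with almost the same data, and the nonlinear phase drives them apart.

Here is, informally, how our argument works. Suppose that at some scale $\ell$ a radial solution has size $1/h$, say $u\approx\varphi/h$. Then $\cos u$ is a WKB function with phase $\varphi/h$. Add to $u$ a tiny spherical shell of width $\ell\sqrt h$. The phase is affine across the shell, so the difference of the two solutions solves a linear wave equation with an explicit source. For a well placed shell, this source sends a wave of frequency $1/(h\ell)$ along an incoming light ray. Focusing at the origin amplifies that wave by a power of $1/h$ which grows with $d$. Thus one of the two solutions is even larger at a smaller scale. The new point is that this instability applies to \emph{any} solution at the scale where it is largest, so it can be repeated indefinitely.

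Three ideas are borrowed. The picture of a cascade of refocusing spherical waves is from \cite{Tao}. The choice of the scale is a doubling argument in the spirit of \cite{PQS}. Passing from repeated instability to a single singular orbit is analogous to Hani's approach to unbounded Sobolev orbits \cite{Hani}.

\begin{rem}
We do not obtain $\mathcal C^\infty$ data for the exact nonlinearity $\sin u$, since the shells that we add are only polynomially small in their frequency. Our dimensions are also larger than Tao's, and we do not claim that they are optimal.
\end{rem}

\begin{rem}
For $d\ge27$, Theorem \ref{thmF} with $F_0=\arctan$ and $\nu=2$ gives a bounded, strictly increasing $F$. Blow-up therefore occurs for a defocusing equation with a strictly convex potential of linear growth.
\end{rem}

In Section \ref{secWKB} we show that a large radial solution is in a WKB regime at a suitable scale, and that its phase has stationary points along incoming rays. In Section \ref{secInst} we prove the two instability statements and iterate them.

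\begin{notations}
Except at the very end, $d=2m+1$ with $m\ge9$, all functions are radial, $r=|x|$ and $\Box=\partial_t^2-\Delta$. We fix $L\ge1$ and a time $T$ with $LT^2\le1$, and consider $F\in\mathcal N$ with $|F|+|F'|\le L$. The constants $C,c_1>0$ may change from line to line. They depend on $m,L,s,\nu$, but not on $T$. The last parameter to be chosen is a large number $K_0$, and $o(1)$ denotes a quantity tending to $0$ as $K_0\to\infty$, uniformly in the solution considered.
\end{notations}

\section{The WKB regime}\label{secWKB}

For a smooth function $f$ of one variable, put
$$\M f(t,r)=\int_{-1}^1 f(t+r\tau)\kappa(\tau)\,d\tau,\qquad \kappa(\tau)=c_m(1-\tau^2)_+^{m-1},\qquad \int\kappa=1.$$
This is the average of the plane waves $f(t+x\cdot\omega)$ over $\omega\in\mathbb S^{d-1}$. Hence $\Box\M f=0$ and $\M f(t,0)=f(t)$.

Fix an even function $q\in\mathcal C_0^\infty(]-1,1[)$, $q\ge0$, $q\not\equiv0$, and let $p=q^{(2m-1)}$. A \emph{pulse} is a function $\delta\,p((t-t_1)/\rho)$. Integrating by parts $2m-1$ times gives
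\begin{equation}\label{shell}
\M p(t,r)=\sum_{j=m-1}^{2m-2}r^{-j-1}\Big(\alpha_j\,q^{(2m-2-j)}(t+r)+\beta_j\,q^{(2m-2-j)}(t-r)\Big),\qquad \beta_{m-1}\ne0.
\end{equation}
In particular $\M p$ is supported in $\{|t+r|\le1\}\cup\{|t-r|\le 1\}$, and $r^m\M p$ is bounded.

If $g$ is a finite sum of pulses supported in $]0,T]$, we denote by $u[F,g]$ the solution of \eqref{nlw} which has the same data as $\M g$ at $t=0$. These data are in $\mathcal C_0^\infty$. We extend $u=u[F,g]$ by $\M g$ for $t\le0$, so that $\Box u=-\mathbf 1_{t>0}F(u)$. We write $f(t)=u(t,0)$. If $g$ vanishes for $t\le a$, so does $f$, by finite speed of propagation.

We measure $f$ in a H\"older norm of order $-3/2$. Let $\B$ be the set of real $\phi\in\mathcal C^2(\R)$ supported in $[-1,1]$ with $|\phi|,|\phi'|,|\phi''|\le1$. Set
$$f[t,\ell,\phi]=\int f(t+\ell\tau)\phi(\tau)\,d\tau,$$
$$N(f,b)=\sup\big\{\ell^{3/2}|f[t,\ell,\phi]|\ :\ \phi\in\B,\ 0<\ell\le1,\ t+\ell\le b\big\}.$$
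Clearly
\begin{equation}\label{Nsup}
N(f,b)\le2\sup_{t\le b}|f(t)|.
\end{equation}
Finally, choose $\phi_0\in\B\cap\mathcal C^\infty$ with $\int p\phi_0>0$, and define the initial pulse
$$g_0(t)=\frac{2K_0\,\ell_0^{-3/2}}{\int p\phi_0}\;p\Big(\frac{t-T/2}{\ell_0}\Big),\qquad \ell_0=K_0^{-1/m}.$$

\begin{assumption}\label{ass}
We have $K\ge K_0$, $\tau_K:=K^{-1/(2m)}\le T/8$ and $T/4\le a\le b\le 3T/4$. The function $g$ is a finite sum of pulses supported in $[a,b]$, and $|g-g_0|\le1$. The solution $u=u[F,g]$ does not blow up by time $T$, and
$$N(f,b)\ge K,\qquad N(f,b+\tau_K)\le 2K.$$
\end{assumption}

Let $D=\{(t,r): t\ge0,\ r\ge 0,\ t+r\le b+\tau_K\}$. The goal of this section is the following description of $u$. The variable $y$ labels the incoming light rays, and $z$ is the rescaled radius.

\begin{prop}\label{propWKB}
There is $\Lambda\ge4$, depending only on $m$, such that for $K_0$ large, Assumption \ref{ass} implies the following. First,
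\begin{equation}\label{global}
|u(t,r)|\le CKr^{-3/2}\quad\text{in }D.
\end{equation}
Second, there are $0<\ell\le\tau_K/(5\Lambda)$, $t_0\in[a-\ell,b]$ and a smooth function $\varphi$ such that, with
$$h=\ell^{3/2}/K,$$
we have, for $|y|\le\Lambda$, $0<z\le\Lambda$ and $|\alpha|\le2$,
\begin{equation}\label{wkb}
u\big(t_0+\ell(y-z),\ell z\big)=\frac1h\varphi(y,z)+O(\ell^2),\qquad |\partial^\alpha\varphi|\le Cz^{-3/2-|\alpha|}.
\end{equation}
Third, there are $|y_0|\le\Lambda/2$ and $1/\Lambda\le z_1<z_2\le\Lambda/2$ such that, for $|y-y_0|\le1/\Lambda$,
\begin{equation}\label{stat}
\left\{
\begin{array}{l}
|\partial_y\varphi(y,z)|\ge1/\Lambda\ \text{ for all } z\in[z_1,z_2],\\[2pt]
\partial_z\varphi(y,z_1),\ \partial_z\varphi(y,z_2)\ \text{have opposite signs and modulus}\ \ge1/\Lambda.
\end{array}
\right.
\end{equation}
\end{prop}

Since $K\ge K_0\ge 1$ and $\ell\le\tau_K$, we have
\begin{equation}\label{hl}
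\ell=o(1),\qquad h\le1/K,\qquad \ell^{-1}\le h^{-2/3}.
\end{equation}

\subsection{Preliminaries: radial linear waves}

We use two classical formulas. Let $H$ be radial, bounded, and zero for $t<0$. Let $w$ be the solution of $\Box w=H$ which vanishes for $t<0$. The forward fundamental solution in $\R^{1+d}$ is a multiple of $\delta^{(m-1)}(t^2-r^2)$ for $t>0$. Expanding it gives, in the sense of distributions in $t$,
\begin{equation}\label{kirch}
w(t,0)=\sum_{j=0}^{m-1}a_j\,\partial_t^jG_j(t),\qquad G_j(c)=\int_0^\infty r^{j+1}H(c-r,r)\,dr,\qquad a_{m-1}\neq0.
\end{equation}
Away from the origin we have (see \cite{Ram})
\begin{equation}\label{legendre}
r^mw(t,r)=\frac12\int_0^t\int_{|r-t+t'|}^{r+t-t'}P_{m-1}\Big(\frac{r^2+r'^2-(t-t')^2}{2rr'}\Big)\,r'^mH(t',r')\,dr'\,dt'.
\end{equation}
Here $P_{m-1}$ is the Legendre polynomial. Its argument lies in $[-1,1]$, so $|P_{m-1}|\le1$.

Next, for any radial $w$ with $\Box w=H$, the functions $\xi=\partial_tw+\partial_rw$ and $\eta=\partial_tw-\partial_rw$ satisfy
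\begin{equation}\label{transport}
(\partial_r-\partial_t)(r^m\xi)=mr^{m-1}\eta-r^mH,\qquad (\partial_r+\partial_t)(r^m\eta)=mr^{m-1}\xi+r^mH.
\end{equation}
They show that a solution is determined by its trace at the origin, up to a small error.

\begin{lem}\label{lemside}
Suppose that $u=u[F,g]$ does not blow up by time $T$. Then, for $t+r\le T$,
$$|u(t,r)-\M f(t,r)|\le Lr^2.$$
\end{lem}

\begin{proof}
Let $w=u-\M f$, so that $|\Box w|\le L$. The function $w$ is $\mathcal C^1$ and piecewise smooth, and $w,\xi,\eta$ vanish at $r=0$. So the supremum $Q$ of $\max(|\xi|,|\eta|)/r'$ over the triangle $|t'-t|+r'\le r$ is finite. Integrating \eqref{transport} along characteristics, starting from the axis, gives $Q\le(mQ+L)/(m+1)$. Hence $Q\le L$, and $|\partial_rw(t,r')|\le Lr'$ for $r'\le r$.
\end{proof}

\begin{lem}\label{lemnorm}
Let $f$ be smooth on $]-\infty,b]$.

{\rm(i)} If $|f[t,r,\phi]|\le M$ for all $\phi\in\B$, then $|\partial^\alpha\M f(t,r)|\le CMr^{-|\alpha|}$ for $|\alpha|\le2$.

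{\rm(ii)} There is a fixed set $\mathcal K$ of smooth functions supported in $[-2,1]$, bounded in each $\mathcal C^k$, with the following property. For every $\phi\in\B$ there is $\tilde\phi\in\mathcal K$ such that
$$\ell^{3/2}|f[t,\ell,\phi-\tilde\phi]|\le \tfrac18N(f,b)\qquad(0<\ell\le1,\ t+\ell\le b).$$
\end{lem}

\begin{proof}
(i) We have $\partial_t\M f=-r^{-1}f[t,r,\kappa']$ and $\partial_r\M f=-r^{-1}f[t,r,(\tau\kappa)']$, and similar formulas for the second derivatives. Since $\kappa\in\mathcal C^{4}(\R)$, all the test functions which appear are constant multiples of elements of $\B$.

(ii) Let $\Phi$ be supported in an interval $J\subset\,]-\infty,b]$, with $|\Phi^{(i)}|\le M\lambda^{-i}$ for $i\le2$, where $\lambda\le\min(1,|J|)$. A partition of unity at scale $\lambda$ gives
$$\Big|\int f\Phi\Big|\le CM|J|\lambda^{-3/2}N(f,b).$$
Take $\vartheta\in\mathcal C_0^\infty(]-1,0[)$ with $\int\vartheta=1$ and $\int\tau\vartheta=0$. For $0<\mu\le 1$ let $\phi_\mu=\phi*\mu^{-1}\vartheta(\cdot/\mu)$. Then $\phi_{\mu/2}-\phi_\mu$ is supported in $[-2,1]$, and its $i$-th derivative is $O(\mu^{2-i})$ for $i\le 2$. The previous inequality, with $\lambda=\mu\ell$, yields
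$$\ell^{3/2}|f[t,\ell,\phi_{\mu/2}-\phi_\mu]|\le C\mu^{1/2}N(f,b).$$
We sum over dyadic $\mu\le\mu_0$ and take $\tilde\phi=\phi_{\mu_0}$, with $\mu_0$ a small constant.
\end{proof}

\subsection{The phase and proof of Proposition \ref{propWKB}}

The stationary points come from a compactness argument.

\begin{lem}\label{lemphase}
There is $\Lambda\ge4$ with the following property. Let $f$ be smooth on $]-\infty,\Lambda]$. Assume that
\begin{equation}\label{normalized}
|f[t,\lambda,\phi]|\le2\lambda^{-3/2}\qquad(\phi\in\B,\ 0<\lambda\le\Lambda,\ t+\lambda\le\Lambda),
\end{equation}
and that $|\int f\tilde\phi|\ge1/4$ for some $\tilde\phi\in\mathcal K$. Then $\varphi(y,z)=\M f(y-z,z)$ satisfies \eqref{stat} for some $y_0,z_1,z_2$ as in Proposition \ref{propWKB}.
\end{lem}

\begin{proof}
Suppose that $f_n$ is a counterexample with $\Lambda=n$. By \eqref{normalized}, the $f_n$ are uniformly bounded on $\mathcal C^2$ test functions supported in any given compact set. After extraction, $f_n\to f_\infty$ in $\mathcal D'(\R)$. As $\mathcal K$ is relatively compact in $\mathcal C^2$, we have $f_\infty\ne0$.

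By Lemma \ref{lemnorm}(i) we may also assume that $\M f_n\to U$ in $\mathcal C^1_{loc}(\{r>0\})$, with $|\partial^\alpha U|\le Cr^{-3/2-|\alpha|}$ for $|\alpha|\le1$. The function $U(\cdot,r)$ is the convolution of $f_\infty$ with $r^{-1}\kappa(\cdot/r)$. It tends to $f_\infty$ as $r\to0$, so $U\not\equiv0$. Also, \eqref{normalized} gives, for each $r>0$ and $\phi\in\B$,
\begin{equation}\label{mean}
\Big|\int U(t+\lambda\tau,r)\phi(\tau)\,d\tau\Big|\le2\lambda^{-3/2}\qquad(t\in\R,\ \lambda>0).
\end{equation}
Let $\xi=\partial_tU+\partial_rU$ and $\eta=\partial_tU-\partial_rU$. Integrating \eqref{transport} for $\M f_n$ and passing to the limit, we obtain on each ray $t+r=y$
$$X(r):=r^m\xi(y-r,r)=m\int_0^rr'^{m-1}\eta(y-r',r')\,dr'.$$

We claim that some ray contains a segment on which $\xi\neq0$ and $\eta$ takes both signs. Suppose not. Then $X$ is monotone on each component of $\{X\ne0\}$, and it vanishes at the left endpoint. So either $X\equiv0$, or there is a single component, which is unbounded and on which $|X|$ is non-decreasing. In both cases $\xi$ and $\eta$ are both $\ge0$ on the whole ray, or both $\le0$. Since $U\to0$ as $r\to\infty$,
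$$U(y-r,r)=\int_r^\infty\eta(y-r',r')\,dr',$$
and $U$ has this sign too. Therefore $U\partial_tU=\frac12U(\xi+\eta)\ge0$ everywhere. If $U(t_1,r)\neq0$, it follows that for $t\ge t_1$ the function $U(\cdot,r)$ keeps its sign and satisfies $|U(t,r)|\ge|U(t_1,r)|$. This contradicts \eqref{mean} with $\phi\ge0$, $t=t_1+\lambda$ and $\lambda\to\infty$. The claim is proved.

We shorten the segment so that $|\eta|\le|\xi|/2$ on it and $\eta$ takes nonzero values of opposite signs at its ends. The function $\varphi_\infty(y,z)=U(y-z,z)$ has $\partial_y\varphi_\infty=(\xi+\eta)/2$ and $\partial_z\varphi_\infty=-\eta$. So $\partial_y\varphi_\infty\neq0$ on the segment, and $\partial_z\varphi_\infty$ has opposite signs at its ends. By $\mathcal C^1$ convergence near the segment, $f_n$ satisfies the conclusion of the lemma with $\Lambda=n$ for large $n$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propWKB}]
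Lemmas \ref{lemside} and \ref{lemnorm}(i) give \eqref{global}.

Since $N(f,b)\ge K$, there are $\ell\le1$, $t_0\le b-\ell$ and $\phi\in\B$ with $\ell^{3/2}|f[t_0,\ell,\phi]|\ge K/2$. As $f$ vanishes for $t\le a$, we have $t_0\ge a-\ell$. Since $N(f,b)\le2K$, Lemma \ref{lemnorm}(ii) provides $\tilde\phi\in\mathcal K$ with
\begin{equation}\label{large}
\ell^{3/2}|f[t_0,\ell,\tilde\phi]|\ge K/4.
\end{equation}
Let us show that $\ell$ is small. Formula \eqref{kirch} with $H=-\mathbf 1_{t>0}F(u)$ gives
\begin{equation}\label{apriori}
|(f-g)[t_0,\ell,\tilde\phi]|\le C\ell^{1-m}.
\end{equation}
Two integrations by parts give $\ell^{3/2}|g_0[t_0,\ell,\tilde\phi]|\le CK_0(\ell_0/\ell)^{3/2}$. As $|g-g_0|\le1$, we deduce from \eqref{large} that
$$K\le CK_0(\ell_0/\ell)^{3/2}+C\ell^{-m}.$$
If we had $\ell\ge\tau_K/(5\Lambda)$, the right-hand side would be at most $CK^{1-\frac3{4m}}+CK^{1/2}$. This is impossible for $K_0$ large. Hence $\ell\le\tau_K/(5\Lambda)$.

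Now let $f^\sharp(t)=h\,f(t_0+\ell t)$. We have $\Lambda\ell\le 1$ and $t_0+\Lambda\ell\le b+\tau_K$. So the bound $N(f,b+\tau_K)\le2K$ gives \eqref{normalized} for $f^\sharp$, and \eqref{large} gives $|\int f^\sharp\tilde\phi|\ge1/4$. Put $\varphi(y,z)=\M f^\sharp(y-z,z)$. Then \eqref{stat} follows from Lemma \ref{lemphase}, and \eqref{wkb} from Lemmas \ref{lemside} and \ref{lemnorm}(i).
\end{proof}

\section{The instability for the nonlinear wave equation}\label{secInst}

\subsection{The error estimates}

In the next two lemmas $H$ is radial, zero for $t<0$, continuous for $0\le t\le T$, and $|H|\le4L$. The function $w$ is continuous, vanishes for $t<0$ and solves $\Box w=H$.

\begin{lem}\label{lemerr}
If $|H|\le2L|w|+R$ in $D$, then
$$\sup_D r^m|w|\le\iint_Dr^mR\,dr\,dt.$$
\end{lem}

\begin{proof}
The set $D$ has area at most $T^2/2$. By \eqref{legendre},
$$\sup_Dr^m|w|\le\frac{LT^2}2\sup_Dr^m|w|+\frac12\iint_Dr^mR\,dr\,dt,$$
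and $LT^2\le1$.
\end{proof}

The second lemma expresses the gain due to focusing. It says that the integral of the source over incoming rays,
$$G(c)=\int_0^\infty r^mH(c-r,r)\,dr,$$
cannot vary quickly unless $w$ is large at the origin. Fix a real function $\chi\in\mathcal C_0^\infty(]-1,1[)$ with $\int\chi=1$ and $\int\tau^j\chi=0$ for $1\le j\le m-2$.

\begin{lem}\label{lemfocus}
Let $0<\lambda\le1$ and $\lambda<c_*\le b+\tau_K-\lambda$. Let $N_w=N(w(\cdot,0),b+\tau_K)$. Then
\begin{multline}\label{focus}
\Big|G(c_*)-\int G(c_*+\lambda\tau)\chi(\tau)\,d\tau\Big|\\
\le C\lambda^{m-5/2}(N_w+1)+C\int_{|c-c_*|\le\lambda}\int_\lambda^\infty r^{m-1}|H(c-r,r)|\,dr\,dc.
\end{multline}
\end{lem}

\begin{proof}
By the moment conditions, there is a function $\Gamma$ supported in $[-1,1]$ with $\Gamma^{(m-1)}=\delta_0-\chi$. It is of class $\mathcal C^{m-3}$, and $\Gamma^{(m-2)}$ is bounded. We test \eqref{kirch} against $\Gamma_\lambda(t)=\lambda^{m-2}\Gamma((t-c_*)/\lambda)$. This is legitimate, by regularization, because the $G_j$ are continuous.

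A fixed multiple of $\Gamma$ belongs to $\B$, so $|\int w(t,0)\Gamma_\lambda\,dt|\le C\lambda^{m-5/2}N_w$. The term $j=m-1$ gives $|a_{m-1}|$ times the left-hand side of \eqref{focus}. For $j\le m-2$ we have $|\Gamma_\lambda^{(j)}|r^{j+1}\le C\max(r,\lambda)^{m-1}$. The region $r\ge\lambda$ gives the last term of \eqref{focus}. The region $r\le\lambda$ contributes at most $C\lambda^{m+1}\le C\lambda^{m-5/2}$.
\end{proof}

\subsection{The instability argument}

We first perturb the data of the sine-Gordon equation, so that $L=2$.

\begin{prop}\label{propdata}
Let $m\ge11$, $s=m+\frac12+\sigma$ with $0<\sigma<\frac{3m-32}7$, and
$$\beta=\frac m2-\frac{16}3-\frac{7\sigma}6>0.$$
Let $T$ be small enough, and then $K_0$ large enough. Under Assumption \ref{ass} with $F=\sin$, there is a pulse $g_1$ supported in $[a-\tau_K,b+\tau_K]$ with
\begin{equation}\label{smallpulse}
\sup|g_1|+\|(\M g_1,\partial_t\M g_1)(0)\|_{\mathcal H^s}\le CK^{-\beta},
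\end{equation}
such that $\tilde u=u[\sin,g+g_1]$ either blows up by time $T$, or has a trace $\tilde f=\tilde u(\cdot,0)$ with $N(\tilde f,b+\tau_K)\ge2K$.
\end{prop}

\begin{proof}
\emph{Choice of the pulse.} Let $\gamma>0$ be a small constant, fixed below. In this proof, $C_\gamma$ denotes constants which may depend on $\gamma$. By \eqref{stat} and the intermediate value theorem, for $h$ small there is $z_0\in[z_1,z_2]$ with $\partial_z\varphi(y_0,z_0)=\sqrt h/\gamma$. Set
$$c_0=t_0+\ell y_0,\qquad r_0=\ell z_0,\qquad \rho=\gamma\ell\sqrt h,\qquad \zeta=\frac{\partial_y\varphi(y_0,z_0)}{h\ell}.$$
By \eqref{wkb} and \eqref{stat}, $|\zeta|$ is comparable to $1/(h\ell)$. Define
$$g_1(t)=\delta\,p\Big(\frac{t-t_1}\rho\Big),\qquad t_1=c_0-2r_0,\qquad \delta=C_1\ell^{-2}h^{m/2-4},$$
where $C_1$ is a large constant, chosen after $\gamma$. Since $5\Lambda\ell\le\tau_K$, the support of $g_1$ is as stated.

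Let $S=\M g_1$. By scaling, the $\mathcal H^s$ norm of $(S,\partial_tS)(t_1)$ is at most $C\delta\rho^{-\sigma}$. The free flow is bounded on $\mathcal H^s$ for times at most $1$. By \eqref{hl},
$$\delta\le\delta\rho^{-\sigma}\le C_\gamma C_1\,h^{\frac m2-4-\frac\sigma2-\frac23(2+\sigma)}=C_\gamma C_1h^\beta\le C_\gamma C_1K^{-\beta}.$$
This proves \eqref{smallpulse}, and in particular $\delta=o(1)$.

\emph{The error.} Assume that $\tilde u$ does not blow up by time $T$. Let $w=\tilde u-u-S$. Then $w$ vanishes for $t\le0$, and for $t>0$
\begin{equation}\label{H}
\Box w=H=\sin u-\sin\tilde u=-S\cos u+O(S^2+|w|),\qquad |H|\le|S|+|w|.
\end{equation}
Put $P=\delta\rho^{m+1}$. By \eqref{shell}, $\iint_Dr^m|S|\,dr\,dt\le CTP$. Lemma \ref{lemerr} gives $r^m|w|\le CTP$ in $D$. Hence, on every ray with $c\le b+\tau_K$,
\begin{equation}\label{wray}
\int_0^c r^m|w(c-r,r)|\,dr\le CT^2P.
\end{equation}

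\emph{The main term.} Fix $B\ge\pi$ such that $|\int\chi(\tau)e^{iB\tau}d\tau|\le1/2$, and let $\lambda=B/|\zeta|$. Then $\lambda$ is comparable to $h\ell$, so $\lambda=o(\rho)$.

Consider a ray $t+r=c$ with $|c-c_0|\le2\lambda$. It misses the incoming part of $S$, because $c_0-t_1=2r_0$ is much larger than $\rho$. It meets the outgoing part only where $|r-r_0|\le\rho$, and at positive times. There \eqref{shell} gives $S=o(1)$ and
$$r^mS(c-r,r)=\delta\rho^m\Big(\beta_{m-1}\,q^{(m-1)}\Big(-2\,\frac{r-r_0}\rho\Big)+o(1)\Big).$$
On the same set, \eqref{wkb} and Taylor's formula give, with $\theta_0=\varphi(y_0,z_0)/h$,
$$u(c-r,r)=\theta_0+\zeta(c-c_0)+\frac{r-r_0}\rho+O(\gamma^2)+o(1).$$
Indeed the quadratic remainder is $O\big((\rho+\lambda)^2/(h\ell^2)\big)$. We insert these two expansions in \eqref{H} and use \eqref{wray}. For $|c-c_0|\le2\lambda$ we obtain
$$G(c)=-P\,\mathrm{Re}\big(Ie^{i\theta_0+i\zeta(c-c_0)}\big)+P\,O\big(\gamma^2+T^2+o(1)\big),$$
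where $I=\beta_{m-1}\int q^{(m-1)}(-2x)e^{ix}dx$. This constant is not zero, since
$$|I|=2^{-m}|\beta_{m-1}|\int q(x)\cos(x/2)\,dx>0.$$

\emph{Conclusion.} Choose $c_*$ with $|c_*-c_0|\le\pi/|\zeta|\le\lambda$ so that the main term of $G$ equals $P|I|\cos\zeta(c-c_*)$. By the choice of $B$, the left-hand side of \eqref{focus} is at least
$$P\Big(\tfrac12|I|-C(\gamma^2+T^2)-o(1)\Big).$$
In the last term of \eqref{focus}, $S$ contributes at most $CP\lambda/\ell=o(P)$, and $w$ at most $CT^2P$ by \eqref{wray}. We now fix $\gamma$ and $T$ small in terms of $|I|$. Lemma \ref{lemfocus} then yields $P\le C\lambda^{m-5/2}(N_w+1)$. Recalling that $K=\ell^{3/2}/h$, we get
$$N_w+1\ge C_\gamma^{-1}\,\delta\,\ell^{7/2}h^{3-m/2}=C_\gamma^{-1}\,K\,\delta\,\ell^2h^{4-m/2}=C_\gamma^{-1}C_1K.$$
We take $C_1=5C_\gamma$. Since $w(\cdot,0)=\tilde f-f-g_1$, it follows that
$$N(\tilde f,b+\tau_K)\ge(5K-1)-2K-2\sup|g_1|\ge2K.\qedhere$$
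\end{proof}

We now keep the data and perturb the nonlinearity. Fix $\theta\in\mathcal C_0^\infty(]-2,2[)$ with $0\le\theta\le1$ and $\theta=1$ on $[-1,1]$.

\begin{prop}\label{propF}
Let $m\ge9$, $\nu\ge0$ and $\beta'=\frac m2-\frac{49}{12}-\nu>0$. Let $K_0$ be large enough. Under Assumption \ref{ass}, there are $v\in\R$ and $\delta>0$ with
$$|v|>2,\qquad \delta(3+|v|)^\nu\le CK^{-\beta'},$$
and with the following property. If $\tilde F=F+\delta\theta(\cdot-v)$, then $\tilde u=u[\tilde F,g]$ either blows up by time $T$, or has a trace $\tilde f$ with $N(\tilde f,b+\tau_K)\ge2K$.
\end{prop}

\begin{proof}
\emph{Choice of the level $v$.} Suppose that $\partial_z\varphi(y,z_1)>0$ in \eqref{stat}; in the other case, replace the maximum below by a minimum. For $|y-y_0|\le1/\Lambda$, the maximum $\mu(y)$ of $\varphi(y,\cdot)$ on $[z_1,z_2]$ is attained at an interior point. The function $\mu$ is continuous. As $\partial_y\varphi$ has constant sign on the rectangle, $|\mu(y)-\mu(y')|\ge|y-y'|/\Lambda$. So the range of $\mu/h$ contains an interval $J$ of length $c_1/h$ on which $c_1/h\le|v|\le C/h$.

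By \eqref{global}, if $v\in J$ and $\theta(u-v)\neq0$ at a point of $D$, then $r\le C\ell$ at that point. Let $D'=D\cap\{|t+r-t_0|\le\Lambda\ell\}$. By Fubini's theorem,
$$\int_J\iint_Dr^m\theta(u-v)\,dr\,dt\,dv\le C\ell^{m+1},\qquad \int_J\iint_{D'}r^m\theta(u-v)\,dr\,dt\,dv\le C\ell^{m+2}.$$
By Chebyshev's inequality, there is $v\in J$ with
\begin{equation}\label{level}
\iint_Dr^m\theta(u-v)\,dr\,dt\le C\ell^{m+1}h,\qquad \iint_{D'}r^m\theta(u-v)\,dr\,dt\le C\ell^{m+2}h.
\end{equation}
We take $\delta=C_1\ell^{-2}h^{m/2-11/4}$, with $C_1$ a large constant. By \eqref{hl},
$$\delta(3+|v|)^\nu\le CC_1h^{\beta'}\le CC_1K^{-\beta'}.$$
In particular $\tilde F\in\mathcal N$ and $|\tilde F|+|\tilde F'|\le2L$ for $K_0$ large.

\emph{The error.} Assume that $\tilde u$ does not blow up by time $T$, and let $w=\tilde u-u$. For $t>0$,
$$\Box w=H=F(u)-\tilde F(\tilde u),\qquad |H+\delta\theta(u-v)|\le2L|w|.$$
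Lemma \ref{lemerr} and \eqref{level} give $r^m|w|\le C\delta\ell^{m+1}h$ in $D$.

\emph{The main term.} Since $v\in J$, there is a point $(y_*,z_*)$ of the rectangle at which $\varphi=hv$ and $\partial_z\varphi=0$. Let $c_*=t_0+\ell y_*$. By \eqref{wkb}, $|u(c_*-r,r)-v|\le1$ for $|r-\ell z_*|\le c_1\ell\sqrt h$. As $\theta\ge0$, the rest of the ray cannot cancel this contribution. Therefore
$$|G(c_*)|\ge\delta\ell^{m+1}\big(c_1\sqrt h-Ch\big).$$

\emph{Conclusion.} Take $\lambda=B\ell\sqrt h$, with $B$ a large constant. The rays with $|c-c_*|\le\lambda$ lie in $D'$ for $t\ge0$. Both the average of $G$ and the last term in \eqref{focus} are at most
$$\frac C\lambda\int_{|c-c_*|\le\lambda}\int_0^\infty r^m|H(c-r,r)|\,dr\,dc\le C\delta\ell^{m+1}\Big(\frac{\sqrt h}B+h\Big),$$
by \eqref{level} and the bound on $w$. We fix $B$ large. Lemma \ref{lemfocus} then gives $\delta\ell^{m+1}\sqrt h\le C\lambda^{m-5/2}(N_w+1)$, that is,
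$$N_w+1\ge c_1\,\delta\,\ell^{7/2}h^{7/4-m/2}=c_1K\,\delta\,\ell^2h^{11/4-m/2}=c_1C_1K.$$
With $C_1=5/c_1$ we obtain $N(\tilde f,b+\tau_K)\ge N_w-2K\ge2K$.
\end{proof}

\subsection{From instability to blow-up}

\begin{proof}[Proof of Theorem \ref{thmSG}]
Assume first that $d=2m+1$. Then \eqref{range} means that $s=m+\frac12+\sigma$ with $0<\sigma<\frac{3m-32}7$. We may decrease $T$, so we take it as in Proposition \ref{propdata}. Set
$$K_n=2^nK_0,\quad a_0=\frac T2-\ell_0,\quad b_0=\frac T2+\ell_0,\quad a_{n+1}=a_n-\tau_{K_n},\quad b_{n+1}=b_n+\tau_{K_n}.$$
For $K_0$ large, $\tau_{K_0}\le T/8$ and all the intervals $[a_n,b_n]$ lie in $[T/4,3T/4]$.

We construct by induction finite sums of pulses $g^n$, supported in $[a_n,b_n]$, such that $u^n=u[\sin,g^n]$ has a trace $f^n$ with
\begin{equation}\label{induction}
N(f^n,b_n)\ge K_n.
\end{equation}
If some $u^n$ blows up by time $T$, the theorem is proved. So we assume that this never happens.

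We start with $g^0=g_0$. By definition, $\ell_0^{3/2}g_0[T/2,\ell_0,\phi_0]=2K_0$. As in \eqref{apriori},
$$\ell_0^{3/2}\big|(f^0-g_0)[T/2,\ell_0,\phi_0]\big|\le C\ell_0^{5/2-m}=CK_0^{1-\frac5{2m}}\le K_0.$$
This gives \eqref{induction} for $n=0$.

Suppose that $g^n$ is constructed. If $N(f^n,b_{n+1})\ge2K_n$, we put $g^{n+1}=g^n$. Otherwise Assumption \ref{ass} holds with $(K,a,b)=(K_n,a_n,b_n)$, and we add to $g^n$ the pulse given by Proposition \ref{propdata}. In both cases \eqref{induction} holds at step $n+1$. The condition $|g^n-g_0|\le1$ is preserved, because $\sum_nCK_n^{-\beta}\le1$ for $K_0$ large.

By \eqref{smallpulse}, the data of $u^n$ converge in $\mathcal H^s$ to a limit supported in $\{|x|\le T\}$. Suppose that the solution with the limit data did not blow up by time $T$. By continuous dependence and the embedding $H^s\subset L^\infty$, the $u^n$ would be uniformly bounded on $[0,T]\times\R^d$. This contradicts \eqref{induction} and \eqref{Nsup}.

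Now let $d=2m+2$. Take the data just constructed in $\R^{2m+1}$, for the same $s$, and multiply them by $\psi(x_d)$, where $\psi\in\mathcal C_0^\infty(\R)$ equals $1$ on $[-2,2]$. The new data are in $\mathcal H^s$. By finite speed of propagation, the two solutions coincide on $|x_d|\le1$ as long as both exist and $t\le T\le 1$. So the new solution also blows up by time $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmF}]
As above, it is enough to treat $d=2m+1$ and $T$ small. Let $L=1+\sup(|F_0|+|F_0'|)$. We repeat the induction with the fixed function $g=g_0$ and with $u^n=u[F_n,g_0]$, starting from the given $F_0$. At each step either $F_{n+1}=F_n$, or Proposition \ref{propF} gives $F_{n+1}=F_n+\delta_n\theta(\cdot-v_n)$. We have
$$\sum_n\delta_n(3+|v_n|)^\nu\le CK_0^{-\beta'}.$$
So, for $K_0$ large, $|F_n|+|F_n'|\le L$ for all $n$. Moreover $F_n$ converges in $\mathcal C_b^\infty$ to some $F\in\mathcal N$, and each $F_n$, as well as $F$, satisfies the inequalities of the theorem with $C_k=\sup|\theta^{(k)}|$.

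If some $u^n$ blows up by time $T$, we take $F_n$ as the nonlinearity. Otherwise \eqref{induction} holds for all $n$, so the $u^n$ are not uniformly bounded on $[0,T]\times\R^d$. By continuous dependence on the nonlinearity, $u[F,g_0]$ blows up by time $T$. In both cases the data are those of $\M g_0$, which belong to $\mathcal C_0^\infty$.
\end{proof}

\begin{rem}
Both the support of the data and the blow-up time are arbitrarily small. The two theorems therefore hold on any closed Riemannian manifold containing a flat ball, for instance on a flat torus.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BvW} P.~Brenner and W.~von Wahl, Global classical solutions of nonlinear wave equations, \emph{Math. Z.} 176 (1981), 87--121.

\bibitem{BC} T.~Buckmaster and J.~Chen, Blowup for the defocusing septic complex-valued nonlinear wave equation in $\R^{4+1}$, arXiv:2410.15619.

\bibitem{BGT} N.~Burq, P.~G\'erard and N.~Tzvetkov, An instability property of the nonlinear Schr\"odinger equation on $S^d$, \emph{Math. Res. Lett.} 9 (2002), 323--335.

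\bibitem{CIP} M.~Cadiot, A.~D.~Ionescu and S.~Palasek, Finite-time blow-up for the real-valued defocusing energy-supercritical NLW, arXiv:2610.06678.

\bibitem{Hani} Z.~Hani, Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations, \emph{Arch. Ration. Mech. Anal.} 211 (2014), 929--964.

\bibitem{PQS} P.~Pol\'a\v cik, P.~Quittner and P.~Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems, I, \emph{Duke Math. J.} 139 (2007), 555--579.

\bibitem{Ram} M.~A.~Rammaha, Finite-time blow-up for nonlinear wave equations in high dimensions, \emph{Comm. Partial Differential Equations} 12 (1987), 677--700.

\bibitem{SWZ1} F.~Shao, D.~Wei and Z.~Zhang, On blow-up for the supercritical defocusing nonlinear wave equation, arXiv:2405.19674.

\bibitem{SWZ2} F.~Shao, D.~Wei and Z.~Zhang, On blow-up for the supercritical defocusing nonlinear scalar wave equation, arXiv:2610.19757.

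\bibitem{Tao} T.~Tao, Finite time blowup for high dimensional nonlinear wave systems with specified smooth nonlinearity, \emph{Comm. Partial Differential Equations} 41 (2016), 1204--1229.

\bibitem{Th} L.~Thomann, The WKB method and geometric instability for nonlinear Schr\"odinger equations on surfaces, \emph{Bull. Soc. Math. France} 136 (2008), 167--193.

\end{thebibliography}
\end{document}
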